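\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=1in,top=1in,right=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\def\twr{\mbox{\rm twr}}

\title{Hypergraph Ramsey numbers and Shelah's cube lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $F_k(r,q)$ be the least $N$ such that every $r$-coloring of the $k$-subsets of $\{1,\ldots,N\}$ contains $k+1$ points whose $k$-subsets receive fewer than $q$ colors. Let $S(d,r)$ be the least $N$ for which Shelah's cube lemma holds in dimension $d$ with $r$ colors. These numbers are bounded by towers of height $k+2-q$ and $d$, respectively. Whether a tower is needed in the cube lemma has been open since Shelah's 1988 proof of the Hales--Jewett theorem. For $S(2,r)$, the grid Ramsey number, the best lower bound was quasipolynomial in $r$.

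We give a new stepping-up construction, based on random strategies in a two-player game, and use it to prove the following.
\begin{itemize}
\item The grid Ramsey number is at least $2^{\Omega(r^{1/3})}$. This determines its tower growth rate, and that of $F_k(r,k)$ for every $k\ge 3$.
\item The cube lemma requires tower-type bounds. The height is at least $d/\log_2(d+1)$ when $r$ is large, and it tends to infinity with $d$ even for two colors.
\item For all $k$ and $q$, the tower height of $F_k(r,q)$ is $t=k+2-q$ up to a factor $O(\log t)$.
\end{itemize}
\end{abstract}

\section{Introduction}

Write $[N]=\{1,\ldots,N\}$, and let $K_N^{(k)}$ be the complete $k$-uniform hypergraph on $[N]$. The tower function is given by $\twr_1(x)=x$ and $\twr_{i+1}(x)=2^{\twr_i(x)}$. Upper bounds in hypergraph Ramsey theory usually come from repeated use of the pigeonhole principle, at the cost of one exponential each time. The basic question is how many of these exponentials are needed.

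\subsection{Classical Ramsey numbers.}

Let $r_k(s,n)$ be the least $N$ that forces a red $K_s^{(k)}$ or a blue $K_n^{(k)}$ in every red-blue coloring of $K_N^{(k)}$. For fixed $s>k\ge 4$, the argument of Erd\H os and Rado \cite{ER} gives $r_k(s,n)\le\twr_{k-1}(n^{O(1)})$. This height was shown to be correct by Mubayi and Suk \cite{MS17}, and independently by Conlon, Fox and Sudakov, for $s\ge k+3$. The case $s=k+2$ was settled in \cite{MS18}, and the case $s=k+1$ recently by Du, Hu, Liu and Wang \cite{DHLW} (see also \cite{FLLN}).

All of these lower bounds rest on the stepping-up method of Erd\H os and Hajnal (see \cite{GRS}). The vertices are the leaves of a binary tree, and the color of a set depends on the levels at which its members branch apart. Such a coloring cannot tell two nearby leaves apart when the rest of the edge is far from both. So if a set of $k+1$ leaves contains several close pairs, each pair produces two edges of the same color. The two problems below ask whether any coloring can avoid such repetitions.

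\subsection{Cliques with few colors.}

For $2\le q\le k+1$, let $F_k(r,q)$ be the least $N$ such that every $r$-coloring of $K_N^{(k)}$ contains a copy of $K_{k+1}^{(k)}$ with fewer than $q$ colors. This is the first case of the hypergraph Erd\H os--Gy\'arf\'as problem, which was studied by Conlon, Fox, Lee and Sudakov \cite{CFLS}. The pigeonhole principle gives $F_k(r,k+1)\le r+k$, and the Erd\H os--Rado argument passes from $k-1$ to $k$ at the cost of one exponential. Hence, for fixed $k$,
\begin{equation}\label{upperF}
F_k(r,q)\le \twr_{k+2-q}\big(r^{O(1)}\big).
\end{equation}

\begin{problem}\label{prob1} {\bf (see \cite{CFLS,MSsurvey})}
Determine the tower growth rate of $F_k(r,q)$.
\end{problem}

For $q=2$ this is an ordinary multicolor Ramsey number, and the height in (\ref{upperF}) is correct, already for tight paths with two edges \cite{DLR}. For $q\ge (k+3)/2$ the repetitions described above are fatal to stepping up. As far as we know, no lower bound exponential in a power of $r$ was available in this range. The smallest case is $F_3(r,3)$, which was shown to be superpolynomial in \cite{CFLS}. We determine the height exactly when $q=k$, and up to a logarithmic factor in general. All logarithms are to base $2$.

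\begin{theorem}\label{cliques}
For every $k\ge 3$ there is a constant $c>0$ such that the following hold for all sufficiently large $r$.
\begin{enumerate}
\item $F_k(r,k)\ge 2^{r^c}$.
\item If $2\le q\le k$ and $t=k+2-q$, then $F_k(r,q)\ge \twr_h(r^c)$, where $h=\lceil t/(12\log t)\rceil$.
\end{enumerate}
\end{theorem}

\subsection{Shelah's cube lemma.}

A \emph{pair} is a set of size two, and a map \emph{separates} a pair if it takes different values on its two elements. For a sequence of pairs $E=(e_1,\ldots,e_d)$, let $E_{-i}$ be the sequence with $e_i$ removed. The pairs in a sequence may overlap or coincide.

A \emph{$(d,r)$-system} on a set $V$ consists of a coloring
$$\chi_i(E_{-i};\,\cdot\,):V\rightarrow[r]$$
for each $i\in[d]$ and each sequence $E_{-i}$ of $d-1$ pairs in $V$. A sequence $E$ is a \emph{cube} if there is no $i$ for which $\chi_i(E_{-i};\,\cdot\,)$ separates $e_i$. Let $S(d,r)$ be the least $N$ such that every $(d,r)$-system on $[N]$ has a cube. Thus $S(d,r)>N$ if and only if there is a cube-free system on a set of size $N$. Clearly $S(d,r)$ is nondecreasing in both variables.

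The cube lemma \cite{Sh} says that $S(d,r)$ is finite. Indeed, $S(1,r)=r+1$ and
$$S(d+1,r)\le r^{S(d,r)^{2d}}+1,$$
because we may choose a pair $e_{d+1}$ that works for all choices of $e_1,\ldots,e_d\subset[S(d,r)]$. For fixed $d$ this gives
\begin{equation}\label{upperS}
S(d,r)\le\twr_d\big(r^{O(1)}\big).
\end{equation}
Shelah's proof of the Hales--Jewett theorem applies the lemma once for each letter of the alphabet, so its bounds are iterated towers. A bound of fixed height in the cube lemma would reduce them to a single tower.

\begin{problem}\label{prob2} {\bf (see \cite{GRS,CFLS})}
Is $S(d,r)$ bounded by a tower whose height does not depend on $d$?
\end{problem}

Most work has concerned $d=2$, the \emph{grid Ramsey problem} of Graham, Rothschild and Spencer \cite{GRS}. Here $S(2,r)$ is the least $N$ such that every $r$-coloring of the edges of the Cartesian product $K_N\times K_N$ contains a rectangle in which opposite sides have equal colors. Shelah's upper bound $r^{\binom{r+1}{2}}+1$ has seen only small improvements (see \cite{Mil}). Graham, Rothschild and Spencer asked whether $S(2,r)$ is polynomial in $r$, and Conlon, Fox, Lee and Sudakov \cite{CFLS} showed that it is not:
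$$S(2,r)\ge 2^{\Omega\left((\log r)^{5/2}/\sqrt{\log\log r}\right)}.$$
This is the closest earlier result to ours.

\begin{theorem} {\bf (Main Result)}\label{main}
\begin{enumerate}
\item For all $r\ge 600$, we have $S(2,r)>2^{\lfloor (r/600)^{1/3}\rfloor}$.
\item For every $d\ge 2$ there is a constant $c>0$ such that, for all sufficiently large $r$,
$$S(d,r)\ge\twr_h(r^c),\qquad\mbox{where}\qquad h=1+\left\lceil\frac{d-1}{\log(d+1)}\right\rceil .$$
\item For all $d\ge 64$, we have $S(d,2)>\twr_{\lfloor\log d\rfloor-4}(12)$.
\end{enumerate}
\end{theorem}

Parts 2 and 3 answer Problem \ref{prob2} in the negative. In particular, one cannot obtain a tower-type bound for the Hales--Jewett numbers by inserting a better estimate for $S(d,r)$ into Shelah's recursion. Together with (\ref{upperF}) and (\ref{upperS}), the first parts of the two theorems give the following.

\begin{corollary}
We have $S(2,r)=2^{r^{\Theta(1)}}$, and $F_k(r,k)=2^{r^{\Theta(1)}}$ for every fixed $k\ge 3$.
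\end{corollary}

The construction has two ingredients. First, a vertex is no longer a leaf of a binary tree. It is a random strategy for a game played on the tree, so the leaf it reaches depends on its opponent. The positions that two strategies can both reach form a critical branching process. They are therefore few enough to be used as colors, although the tree is exponentially large. Second, the resulting colorings define a tournament on any family of pairs, and a dominating set in this tournament reduces the cube problem to an exponentially smaller one.

The tools we borrow are standard: protocol trees from communication complexity, generating functions for branching processes, greedy domination in tournaments \cite{E63}, and the modular-sum strategy from hat guessing games \cite{BHKL}. Our results do not improve the bounds on $r_k(s,n)$ itself.

We prove part 1 of Theorem \ref{main} in Section \ref{grid}, and parts 2 and 3 in Section \ref{step}. Theorem \ref{cliques} is deduced in Section \ref{few}. We have not optimized the constants.

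\section{The grid Ramsey problem}\label{grid}

In this section, we prove the following lemma.

\begin{lemma}\label{key}
Let $m\ge 1$ be an integer, and set $N=2^m$ and $M=600m^3$. One can assign to each pair $e\subset[N]$ two maps $\alpha_e,\beta_e:[N]\rightarrow[M]$ so that, for all pairs $e,f\subset [N]$, either $\alpha_e$ separates $f$ or $\beta_f$ separates $e$.
\end{lemma}

Setting $\chi_1(f;\,\cdot\,)=\beta_f$ and $\chi_2(e;\,\cdot\,)=\alpha_e$ gives a cube-free $(2,M)$-system on $[N]$. Hence $S(2,600m^3)>2^m$, which is part 1 of Theorem \ref{main}.

\medskip

\noindent{\bf Proof of Lemma \ref{key}.}
Set $D=2m$. A \emph{word} is a binary string of length at most $2D$. Two players, Left and Right, build a word of length $2D$ by appending letters in turn. Thus a word of length less than $2D$ \emph{belongs} to Left if its length is even, and to Right if its length is odd.

A \emph{strategy} for a player is a map $\sigma$ from the words belonging to that player to $\{0,1\}$. A word $w$ is \emph{consistent} with $\sigma$ if every proper prefix $u$ of $w$ that belongs to this player is followed in $w$ by the letter $\sigma(u)$. Given one strategy for each player, the words consistent with both are exactly the prefixes of a single word of length $2D$.

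\begin{claim}\label{random}
There are strategies $\sigma_1,\ldots,\sigma_N$ for Left and $\tau_1,\ldots,\tau_N$ for Right such that, for all $x\ne x'$ and $y\ne y'$,
\begin{enumerate}
\item[(a)] no word of length $2D$ is consistent with all of $\sigma_x,\sigma_{x'},\tau_y,\tau_{y'}$;
\item[(b)] at most $M$ words are consistent with both $\sigma_x$ and $\sigma_{x'}$, and at most $M$ words are consistent with both $\tau_y$ and $\tau_{y'}$.
\end{enumerate}
\end{claim}

We first deduce the lemma from the claim. For $e=\{x,x'\}$ and $y\in[N]$, let $\alpha_e(y)$ be the longest word consistent with $\sigma_x$, $\sigma_{x'}$ and $\tau_y$. For $f=\{y,y'\}$ and $x\in[N]$, let $\beta_f(x)$ be the longest word consistent with $\tau_y$, $\tau_{y'}$ and $\sigma_x$. By (b), each of these maps takes at most $M$ values. We rename its values as distinct elements of $[M]$, separately for each map.

Given $e=\{x,x'\}$ and $f=\{y,y'\}$, let $w$ be the longest word consistent with all four strategies. By (a), its length is less than $2D$. There are two cases.

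\medskip

\noindent\emph{Case 1.} Suppose that $w$ belongs to Right. Then both $w0$ and $w1$ are consistent with $\sigma_x$ and $\sigma_{x'}$, so the maximality of $w$ gives $\tau_y(w)\ne\tau_{y'}(w)$. The word $\alpha_e(y)$ begins with $w$ followed by $\tau_y(w)$, while $\alpha_e(y')$ begins with $w$ followed by $\tau_{y'}(w)$. Hence $\alpha_e$ separates $f$.

\medskip

\noindent\emph{Case 2.} Suppose that $w$ belongs to Left. The same argument with the players exchanged shows that $\beta_f$ separates $e$.

\medskip

\noindent\emph{Proof of Claim \ref{random}.} Choose all values of all $2N$ strategies independently and uniformly from $\{0,1\}$. A fixed word of length $2D$ is consistent with a given strategy with probability $2^{-D}$. Therefore (a) fails with probability at most
$$\binom N2^2\,2^{2D}\,2^{-4D}<\frac{N^4}{4}\,2^{-4m}=\frac14 .$$

For (b), fix two of the strategies of one player. Call a word a \emph{node} if it belongs to that player and is consistent with both strategies. At a node, the strategies disagree with probability $1/2$, and then no longer node extends it. Otherwise they append the same letter, and the two possible replies of the opponent give two new nodes, unless the game has ended. So the nodes form a branching process in which each individual has $0$ or $2$ children with equal probability.

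Let $X_j$ be the total size of the first $j$ generations of this process, started from one individual. Then $X_0=0$, and $X_j$ has the distribution of $1+\xi(X'_{j-1}+X''_{j-1})$, where $\xi$ is uniform on $\{0,1\}$, the variables $X'_{j-1},X''_{j-1}$ are copies of $X_{j-1}$, and all three are independent. For two strategies of Left, the number of nodes is a copy of $X_D$. For two strategies of Right it is the sum of two copies of $X_D$, started from the words $0$ and $1$.

Set $\theta=1/(8D^2)$ and write $\mathbb{E}\,e^{\theta X_j}=1+a_j$. Then $a_0=0$ and
$$1+a_j=e^{\theta}\,\frac{1+(1+a_{j-1})^2}{2}=e^{\theta}\left(1+a_{j-1}+\frac{a_{j-1}^2}{2}\right).$$
We show by induction that $a_j\le 4j\theta$ for $j\le D$. The induction hypothesis gives $0\le a_{j-1}\le 4D\theta=1/(2D)$, so $a_{j-1}^2/2\le\theta$ and $1+a_{j-1}+\theta\le 3/2$. Since $e^\theta\le 1+2\theta$, we obtain
$$1+a_j\le(1+2\theta)(1+a_{j-1}+\theta)\le 1+a_{j-1}+4\theta,$$
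as required. Hence $\mathbb{E}\,e^{\theta X_D}\le 3/2$. As $\theta=1/(32m^2)$, Markov's inequality gives
$$\mathbb{P}\big(X_D\ge 96m^3\big)\le \tfrac32\, e^{-3m}.$$
There are $3\binom N2$ copies of $X_D$ to consider, so the probability that one of them is at least $96m^3$ is less than $\frac94(4/e^3)^m<\frac12$.

Thus we can fix the strategies so that (a) holds and any two strategies of the same player have at most $192m^3$ nodes. A word of length at least two that is consistent with both strategies extends a node by one or two letters, and each node has at most three consistent extensions of this kind. The number of words consistent with both is therefore at most $3+3\cdot192m^3\le M$. This proves the claim and the lemma. \qed

\section{Stepping up for the cube lemma}\label{step}

We now show that adding a few coordinates gains an exponential. The first lemma adds only logarithmically many coordinates, but increases the number of colors.

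\begin{lemma}\label{dominate}
Let $d\ge 2$ and $g=\lfloor\log(d+1)\rfloor$. If $S(d-g,r)>(600m^3)^{2g}$, then $S(d,r^{2^d})>2^m$.
\end{lemma}

\begin{proof}
Note that $1\le g\le d-1$. Take $N$, $M$, $\alpha_e$ and $\beta_e$ from Lemma \ref{key}, and put $\phi_e=(\alpha_e,\beta_e)$. For any two pairs $e$ and $f$, either $\phi_e$ separates $f$ or $\phi_f$ separates $e$. Given $E=(e_1,\ldots,e_d)$ and a $g$-subset $A\subset[d]$, define
$$\phi_A:[N]\rightarrow[M]^{2g},\qquad \phi_A(x)=\big(\phi_{e_a}(x)\big)_{a\in A}.$$
This map depends only on the pairs $e_a$ with $a\in A$.

For every $E$, there is a $g$-subset $A$ such that $\phi_A$ separates every $e_j$ with $j\notin A$. To see this, choose a tournament on $[d]$ in which $a\rightarrow j$ implies that $\phi_{e_a}$ separates $e_j$. Repeatedly put a vertex of maximum outdegree into $A$, and delete it together with its outneighbors. If $n$ vertices remain before such a step and $n'$ remain after it, then $n'+1\le(n+1)/2$. So no vertex remains after at most $g$ steps, and we enlarge $A$ to size $g$ if necessary.

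Let $\chi$ be a cube-free $(d-g,r)$-system on $[M]^{2g}$. For each $A$, index its coordinates by $[d]\setminus A$ in increasing order. For $i\notin A$, set
$$\psi_{i,A}(E_{-i};x)=\chi_i\Big(\big(\phi_A(e_j)\big)_{j\notin A\cup\{i\}}\,;\,\phi_A(x)\Big)$$
if $\phi_A$ separates all $e_j$ with $j\notin A\cup\{i\}$, and set $\psi_{i,A}(E_{-i};x)=1$ otherwise. Since $i\notin A$, this does not depend on $e_i$. Let $\psi_i(E_{-i};x)$ be the list of these values over all $g$-subsets $A$ that avoid $i$. Then $\psi$ is a system on $[N]$ with at most $r^{2^d}$ colors.

Given $E$, choose $A$ as above. The images $\phi_A(e_j)$ with $j\notin A$ are pairs, and they do not form a cube of $\chi$. Hence $\psi_{i,A}(E_{-i};\,\cdot\,)$ separates $e_i$ for some $i\notin A$, and so does $\psi_i(E_{-i};\,\cdot\,)$. Thus $\psi$ is cube-free.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}, part 2.}
Define $h(1)=1$, and $h(d)=1+h(d-g)$ for $d\ge 2$, where $g=\lfloor\log(d+1)\rfloor$. Starting from $d$, every step of this recursion lowers the argument by at most $\log(d+1)$. Hence $h(d)\ge 1+\lceil (d-1)/\log(d+1)\rceil$.

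We prove by induction on $d$ that $S(d,r)\ge\twr_{h(d)}(r^{c_d})$ for some $c_d>0$ and all large $r$. This is clear for $d=1$. For $d\ge 2$, let $S'=S(d-g,\lfloor r^{2^{-d}}\rfloor)$ and $m=\lceil (S')^{1/(7g)}\rceil$. When $r$ is large we have $(600m^3)^{2g}<S'$, so Lemma \ref{dominate} gives $S(d,r)>2^m$. By the induction hypothesis, $m\ge\twr_{h(d)-1}(r^{c_d})$ for a suitable $c_d>0$ and all large $r$. \qed

\medskip

The next lemma doubles the dimension and keeps the number of colors fixed.

\begin{lemma}\label{double}
If $S(d,r)>(600m^3)^d$, then $S(2d,r)>2^m$.
\end{lemma}

\begin{proof}
Use the notation of Lemma \ref{key}, and let $\chi$ be a cube-free $(d,r)$-system on $[M]^d$. For a sequence $(e_1,\ldots,e_d,f_1,\ldots,f_d)$ of pairs in $[N]$, consider the maps
$$\alpha=(\alpha_{e_1},\ldots,\alpha_{e_d})\qquad{\rm and}\qquad\beta=(\beta_{f_1},\ldots,\beta_{f_d})$$
from $[N]$ to $[M]^d$. In the coordinates of $e_i$ and $f_i$, use the colorings
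$$x\mapsto\chi_i\big((\beta(e_j))_{j\ne i}\,;\beta(x)\big)\qquad{\rm and}\qquad y\mapsto\chi_i\big((\alpha(f_j))_{j\ne i}\,;\alpha(y)\big),$$
respectively. If one of the images required in a formula is not a pair, use a constant coloring in its place. The first coloring does not depend on $e_i$ and the second does not depend on $f_i$, so this is a $(2d,r)$-system.

If $\alpha$ separates every $f_j$, then $(\alpha(f_1),\ldots,\alpha(f_d))$ is a sequence of pairs that is not a cube of $\chi$. So some $f_i$ is separated by its own coloring. Otherwise there is an $f_j$ that no $\alpha_{e_i}$ separates. By Lemma \ref{key}, the map $\beta_{f_j}$, and hence $\beta$, then separates every $e_i$. In this case some $e_i$ is separated by its own coloring.
\end{proof}

Finally, we trade colors for coordinates.

\begin{lemma}\label{hats}
For all $b,d\ge 1$, we have $S(bd,2)\ge S(d,2^b)$.
\end{lemma}

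\begin{proof}
Let $\chi$ be a cube-free $(d,2^b)$-system on $V$, and regard its colors as strings of bits indexed by $\mathbb{Z}_b$. For each $E=(e_1,\ldots,e_d)$, fix $\eta(E)\in\mathbb{Z}_b$ such that, for some $i$, bit number $\eta(E)$ of $\chi_i(E_{-i};\,\cdot\,)$ separates $e_i$.

Divide a sequence of $bd$ pairs into blocks $E^a$ of length $d$, indexed by $a\in\mathbb{Z}_b$. In coordinate $i$ of block $a$, color $x$ with bit number $a-\sum_{a'\ne a}\eta(E^{a'})$ of $\chi_i(E^a_{-i};x)$. This defines a $(bd,2)$-system on $V$. The block with index $a=\sum_{a'}\eta(E^{a'})$ uses bit number $\eta(E^a)$, so one of its pairs is separated by its own coloring.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}, part 3.}
Let $T_j=\twr_j(12)$ and $m_j=2^{j+3}T_j$. We claim that $S(2^j,2^{32})>2^{m_j}$ for all $j\ge 1$. For $j=1$ this follows from Lemma \ref{key}, since $600\cdot192^3<2^{32}$. As $T_j\ge j+11$, we have
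$$\log\big(600m_{j+1}^3\big)\le 10+3(j+4)+3T_j\le 8T_j .$$
Hence $(600m_{j+1}^3)^{2^j}\le 2^{m_j}$, and Lemma \ref{double} gives the inductive step. Now take $j=\lfloor\log d\rfloor-5\ge 1$. By Lemma \ref{hats},
$$S(d,2)\ge S(32\cdot 2^j,2)\ge S(2^j,2^{32})>2^{m_j}\ge T_{j+1},$$
which is the required bound. \qed

\section{Cliques with few colors}\label{few}

Throughout this section $t=k+2-q$. One direction of the connection between $F_k(r,q)$ and the cube lemma is easy: if $2t\le k+1$, then
$$F_k(r,q)\le t\,S(t,r)+k.$$
Indeed, take $t$ disjoint sets of size $S(t,r)$ and fix $k+1-2t$ further points. The cube lemma supplies one pair from each set such that, in the resulting set of $k+1$ points, deleting either member of a given pair leaves the same color. This set spans at most $k+1-t=q-1$ colors.

We need a converse. For $k=q=3$ one was proved in \cite{CFLS}. In general, the difficulty is that the repeated colors need not come from disjoint pairs.

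\medskip

\noindent{\bf Proof of Theorem \ref{cliques}.}
For a $k$-set $U\subset[N]$ and a \emph{position} $p\in[k]$, let $U(p)$ be the $p$th smallest element of $U$. Let $\chi$ be a cube-free $(d,r)$-system on $[N]$, where $d\le k$. The \emph{record} of $U$ is the list of all values
$$\chi_i\Big(\big(\{U(a_j),U(b_j)\}\big)_{j\ne i}\,;\,U(p)\Big),$$
indexed by $i\in[d]$ and by the positions $p$ and $a_j<b_j$. There are at most $r^{k^{2d}}$ records.

Consider a coloring of the $k$-sets in which the color of a set determines its record. Let $v_1<\cdots<v_{k+1}$, and let $U_a$ be the $k$-set obtained from these points by deleting $v_a$. Then $U_a(p)=v_p$ for $p<a$, and $U_a(p)=v_{p+1}$ for $p\ge a$. In particular, $U_p$ and $U_{p+1}$ differ only in position $p$.

Define a multigraph $\Gamma$, with loops allowed, whose vertices are the colors of $U_1,\ldots,U_{k+1}$. Its edge set is $[k]$, and edge $p$ joins the color of $U_p$ to the color of $U_{p+1}$. Clearly $\Gamma$ is connected. A set of edges $Z$ \emph{blocks} an edge $p$ if $p\in Z$ or $p$ is a bridge of $\Gamma-Z$. If $Z$ does not block $p$, then neither does any subset of $Z$. Put $J(p)=\{p-1,p,p+1\}\cap[k]$.

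\begin{claim}\label{block}
There are no edges $p_1,\ldots,p_d$ of $\Gamma$ such that, for every $i$, the set $Z_i=\bigcup_{j\ne i}J(p_j)$ does not block $p_i$.
\end{claim}

\noindent\emph{Proof of Claim \ref{block}.} Suppose that there are, and note that $|p_i-p_j|\ge 2$ for $i\ne j$. Let $e_j=\{v_{p_j},v_{p_j+1}\}$ and $E=(e_1,\ldots,e_d)$. Fix $i$ and write $p=p_i$. In both $U_p$ and $U_{p+1}$, the pair $e_j$ occupies positions $p_j,p_j+1$ if $p_j<p$, and positions $p_j-1,p_j$ if $p_j>p$. Hence there is an entry $\psi$ of the record, depending only on the elements in the positions $Z_i\cup\{p\}$, such that
$$\psi(U_p)=\chi_i(E_{-i};v_{p+1})\qquad{\rm and}\qquad\psi(U_{p+1})=\chi_i(E_{-i};v_p).$$
Since the color determines the record, $\psi$ is a function on the vertices of $\Gamma$. If $b\notin Z_i\cup\{p\}$, then $U_b$ and $U_{b+1}$ agree in all positions of $Z_i\cup\{p\}$, so $\psi$ takes the same value at both ends of edge $b$. As $Z_i$ does not block $p$, the ends of $p$ are joined by a path of such edges, possibly of length zero. Therefore $\psi(U_p)=\psi(U_{p+1})$. This holds for every $i$, so $E$ is a cube of $\chi$, a contradiction. This proves the claim.

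\medskip

We now prove part 1. Let $N=2^m$, and let $\chi$ be the cube-free $(2,600m^3)$-system from Section \ref{grid}. For $u<v$, let $\delta(u,v)$ be the most significant binary digit in which $u-1$ and $v-1$ differ. As in the usual stepping-up argument, $\delta(u,v)\ne\delta(v,w)$ whenever $u<v<w$. Color a $k$-set $U$ by its record together with the list of values $\delta(U(p),U(p+1))$ for $p<k$. The number of colors is at most $(600m^3)^{k^4}m^{k-1}$.

Suppose that $U_1,\ldots,U_{k+1}$ receive at most $k-1$ colors. If $b\ge a+2$, then positions $a,a+1$ contain $v_a,v_{a+1}$ in $U_b$ and $v_{a+1},v_{a+2}$ in $U_a$. So $U_a$ and $U_b$ have different colors. Each color therefore appears either once, or on two consecutive sets $U_p,U_{p+1}$. At least two colors must appear twice, so $\Gamma$ has loops $p_1,p_2$ with $|p_1-p_2|\ge 2$. This contradicts Claim \ref{block}. Hence
$$F_k\big((600m^3)^{k^4}m^{k-1},\,k\big)>2^m,$$
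and part 1 follows.

\medskip

For part 2, we may assume that $t\ge 24$. Otherwise $h=1$, and the result follows from part 1 because $F_k(r,q)\ge F_k(r,k)$. Set $d=\lfloor t/12\rfloor\ge 2$. We show that
\begin{equation}\label{transfer}
F_k\big(r^{k^{2d}},q\big)\ge S(d,r).
\end{equation}
Take a cube-free $(d,r)$-system on $N=S(d,r)-1$ points, and color every $k$-set by its record. Suppose that some $k+1$ points span at most $q-1$ colors. Let $T$ be a spanning tree of the corresponding multigraph $\Gamma$, and let $B$ be the set of edges outside $T$. Then $|B|\ge k-(q-2)=t$.

Any set of edges $Z$ blocks at most $|Z|$ members of $B$. Indeed, suppose that $\ell$ members of $B\setminus Z$ are bridges of $\Gamma-Z$. Deleting them from $\Gamma-Z$ leaves at least $\ell+1$ components. What remains still contains the spanning forest $T-Z$, which has $|Z\cap T|+1$ components. So $\ell\le|Z\cap T|$, and the number of blocked members of $B$ is $\ell+|Z\cap B|\le|Z|$.

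Choose $p_1,\ldots,p_{2d}$ independently and uniformly from $B$. Given the other choices, the probability that $\bigcup_{j\ne i}J(p_j)$ blocks $p_i$ is at most $6d/t\le 1/2$. So for some outcome there are at least $d$ indices $i$ for which $p_i$ is not blocked. Keeping only $d$ of these indices contradicts Claim \ref{block}. This proves (\ref{transfer}).

By (\ref{transfer}) and part 2 of Theorem \ref{main}, the number $F_k(r,q)$ is at least a tower in a power of $r$ whose height is an integer no smaller than
$$1+\frac{d-1}{\log(d+1)}\ \ge\ 1+\frac{t-23}{12\log t}\ \ge\ \frac{t}{12\log t}.$$
This completes the proof. \qed

\medskip

The first tower height left open for the cube lemma is that of $S(3,r)$, which lies between $2^{\Omega(r^{1/3})}$ and $2^{2^{r^{O(1)}}}$. The logarithmic loss in Theorems \ref{cliques} and \ref{main} comes only from the size of the dominating set in Lemma \ref{dominate}, and we do not know whether it is necessary.

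\end{document}
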